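# From N fermions to Vlasov–Poisson: a short proof by the Pauli principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Lee and Liew stated that the Husimi function of $N$ fermions, with Coulomb interaction smoothed at scale $N^{-\epsilon}$, $\epsilon<1/24$, converges along a subsequence to "the solution" of the Vlasov–Poisson equation. We give a short proof whenever that solution is unique among bounded finite-energy solutions. The proof allows every vanishing cutoff, and also no cutoff. We verify uniqueness for generic data and for all data with fast momentum decay. For data with several solutions we prove only that the limit is an average of solutions. The original proof contains an error and does not settle that case either.

## 1. Setting and results

Let $\hbar=N^{-1/3}$, $\hat p=-i\hbar\nabla$, $\kappa=(2\pi)^{-3}$ and $\beta=\beta_N\ge0$. On the antisymmetric space $L^2_a(\mathbb R^{3N})$ let $\Psi_t=e^{-itH/\hbar}\Psi_0$, where

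$$H=\sum_j\tfrac12\hat p_j^2+\frac1N\sum_{i<j}V_\beta(x_i-x_j),\qquad V_\beta(x)=\frac2{\sqrt\pi}\int_0^{1/\beta}e^{-s^2|x|^2}ds.\tag{1}$$

Thus $V_0=|x|^{-1}$, and $V_\beta=|x|^{-1}*(\pi\beta^2)^{-3/2}e^{-|x|^2/\beta^2}$ for $\beta>0$.

Fix a real $f\in H^1(\mathbb R^3)$ with $\|f\|_2=1$ and $|x|f\in L^2$. For $z=(q,p)\in\mathbb R^6$ put

$$f_z(x)=\hbar^{-3/4}f\Big(\frac{x-q}{\sqrt\hbar}\Big)e^{ip\cdot x/\hbar},\qquad g^N_t(z)=\kappa\,\langle f_z,\gamma_tf_z\rangle .$$

Here $\gamma_t$ is the one-particle density matrix of $\Psi_t$, with trace $N$. The Husimi function $g_t^N$ is a probability density bounded by $\kappa$.

In the notation of [1], $g_t^N=\kappa\, m_{N,t}$, the normalization used in Proposition 3.2 there. The Gaussian printed in [1] has mass $2^{-3/2}$. We give it mass one, as the limit equation requires. Any other positive coupling constant is treated identically.

Let $\mathcal K=\{g:0\le g\le\kappa,\ \int g\le1\}$. It is compact and metrizable in the weak-$*$ topology of $L^\infty(\mathbb R^6)$. Write

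$$g(\phi)=\int\phi g,\qquad \rho_g=\int g\,dp,\qquad K(x)=\frac{x}{|x|^3},\qquad E_g=K*\rho_g .$$

Test functions are real throughout. Fix $T>0$. A **solution** is a continuous curve $g:[0,T]\to\mathcal K$ with $\sup_t\int|p|^2g_t<\infty$ such that, for all $\phi\in C_c^\infty(\mathbb R^6)$,

$$g_t(\phi)=g_0(\phi)+\int_0^tb_\phi(g_s)\,ds,\qquad b_\phi(g)=g\big(p\cdot\nabla_q\phi+E_g\cdot\nabla_p\phi\big).\tag{2}$$

This is the repulsive Vlasov–Poisson equation in the sense of distributions.

**Theorem 1.** *Let $\beta_N\to0$; the choice $\beta_N=0$ is allowed. Let the initial states be normalized Slater determinants such that $\sup_N\int|p|^2g_0^N<\infty$ and $g_0^N\rightharpoonup g^{\rm in}$ weakly in $L^1$.*

*(a) There are a subsequence and a random solution $g$, with $g_0=g^{\rm in}$ almost surely, such that $g_t^N\rightharpoonup\mathbb E g_t$ weakly in $L^1$ for every $t\in[0,T]$.*

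*(b) If the solution $g$ with datum $g^{\rm in}$ is unique, then the whole sequence satisfies $g^N_t\rightharpoonup g_t$ weakly in $L^1$ for every $t\in[0,T]$.*

By dominated convergence, the limits also hold against test functions in $L^1(0,T;L^\infty)$, as in [1].

**Theorem 2.** *Let $g^{\rm in}\in\mathcal K$ have mass one.*

*(a) If $\int e^{a|p|^3}g^{\rm in}<\infty$ for some $a>0$, there is exactly one solution with datum $g^{\rm in}$.*

*(b) Let $\mathcal D$ be the set of probability densities in $\mathcal K\cap L^1((1+|q|+|p|^2)dz)$, a complete metric space for that weighted norm. The data with more than one solution form a meagre subset of $\mathcal D$.*

No smoothness is needed in (a). It covers, for example, $g^{\rm in}=\kappa\mathbf 1_\Omega$ for any bounded measurable $\Omega$ of volume $\kappa^{-1}$.

### Earlier work

The Vlasov limit is due to Narnhofer and Sewell [2] for analytic interactions and to Spohn [3] for $C^2$ interactions. Lipschitz forces are treated in [4, 5] and, with magnetic fields, in [6].

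For the Coulomb potential, Porta, Rademacher, Saffirio and Schlein [7] derive Hartree–Fock dynamics under an assumption on the Hartree–Fock solution. Golse and Paul [8] treat monokinetic limits. Chong, Lafleche and Saffirio [9] treat regular mixed states, for vanishing times or with a cutoff.

Theorem 3.1 of Chen, Lee and Liew [1] has the hypotheses of Theorem 1. It also assumes $\beta_N=N^{-\epsilon}$ with $0<\epsilon<1/24$, a bounded first moment in $q$, and a nonnegative compactly supported $f$. It asserts that a subsequence converges to "the solution" of (2). We know of no proof other than the one in [1], whose key estimate is incorrect (Section 7).

### What is new, and what is not proved

Whenever "the solution" is well defined, Theorem 1(b) proves the statement of [1] under weaker hypotheses, for the whole sequence, and also for the exact Coulomb potential.

If "the solution" is read as "some solution", then **we fall short for data that have several solutions**. For those we prove only Theorem 1(a). A recent preprint [10] gives finite-energy examples of nonuniqueness, so uniqueness cannot be taken for granted.

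The simplification comes from one observation: by the Pauli principle, the Vlasov–Poisson equation holds for macroscopic observables up to an error that vanishes *in operator norm* (Lemma 4). The Coulomb singularity is handled by a single one-body computation. No residual estimates, oscillatory integrals or Aubin–Lions argument are needed.

The surrounding ideas are known. Asymptotically commuting observables and averages of Vlasov solutions go back to [2, 3]. The persistence of the Pauli bound in the limit appears in [11]. Ammari and Nier [12] used a Liouville equation and the superposition principle for bosons.

## 2. Tools

### Quoted results

Besides Gelfand's theorem on commutative $C^*$-algebras, Theorem 1 uses two general results.

**Lieb–Thirring inequality** [13]. For orthonormal $e_j\in H^1(\mathbb R^3)$,
$$\int\Big(\sum_j|e_j|^2\Big)^{5/3}\le C\sum_j\|\nabla e_j\|_2^2 .$$

**Superposition principle** [14, Theorem 7.1]. Let $I$ be finite or countable. Let $(\nu_t)_{t\in[0,T]}$ be a weakly continuous family of probability measures on $\mathbb R^I$. Let $c(t,x)$ be a Borel vector field with $\int_0^T\!\int|c_i|\,d\nu_t\,dt<\infty$ for each $i$. Suppose that
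$$\frac d{dt}\int\Theta\,d\nu_t=\int c\cdot\nabla\Theta\,d\nu_t$$
in distributions, for every $C_b^1$ function $\Theta$ of finitely many coordinates. Then there is a random continuous curve $X$ such that $X_t$ has law $\nu_t$ and, almost surely, $X_t=X_0+\int_0^tc(s,X_s)\,ds$ in each coordinate.

### The Pauli bound

For a one-body operator $B$ put $M(B)=N^{-1}\sum_iB_i$ and $\|B\|_*=N^{-1}\operatorname{Tr}|B|$. On antisymmetric functions of any number of particles, $\sum_i(|u\rangle\langle v|)_i=a^*(u)a(v)$ has norm at most $\|u\|\|v\|$. The singular value decomposition therefore gives $\|\sum_iB_i\|\le\operatorname{Tr}|B|$. We thus have

$$\|M(B)\|\le\min(\|B\|,\|B\|_*),\qquad [M(B),M(B')]=N^{-1}M([B,B']).\tag{3}$$

Now let $B(y)$ depend measurably on $y\in\mathbb R^3$. If $x_j=y$ is frozen, an antisymmetric $\Psi$ remains antisymmetric in the other variables. Applying the same bound for each $j$ and $y$ gives

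$$\Big\|\frac1{N^2}\sum_j\sum_{i\ne j}B(x_j)_i\Psi\Big\|\le\sup_y\|B(y)\|_*\,\|\Psi\|.\tag{4}$$

### Macroscopic observables

For bounded $\phi$ define

$$\operatorname{Op}(\phi)=\kappa N\int\phi(z)|f_z\rangle\langle f_z|\,dz,\qquad A(\phi)=M(\operatorname{Op}\phi).$$

Then $\langle\Psi_t,A(\phi)\Psi_t\rangle=g_t^N(\phi)$, and $\operatorname{Op}$ preserves positivity. By Plancherel's theorem, $\operatorname{Op}(\chi(q))$ is multiplication by $\chi*|f_0|^2$. In particular $\operatorname{Op}(1)=1$. Likewise, since $f$ is real, $\operatorname{Op}(|p|^2)=\hat p^2+\hbar\|\nabla f\|_2^2$ as quadratic forms. Using (3) and $V_\beta\ge0$, we obtain

$$\|\operatorname{Op}\phi\|_*\le\kappa\|\phi\|_1,\qquad\|A(\phi)\|\le\min(\|\phi\|_\infty,\kappa\|\phi\|_1),\tag{5}$$

$$0\le A(\phi)\le 2H/N+C\hbar\qquad\text{if }0\le\phi\le|p|^2.\tag{6}$$

For $\phi\in C_c^\infty$, the operators $\operatorname{Op}(\phi)$ and $A(\phi)$ are bounded on $H^1$, which is the form domain of $H$. Commutators with unbounded operators are understood as forms on $H^1$.

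### Solutions conserve mass

For $g\in\mathcal K$, optimizing $\rho_g\le CL^3+L^{-2}\int|p|^2g\,dp$ over $L$ gives $\int\rho_g^{5/3}\le C\int|p|^2g$. Since $K\in L^{5/4}+L^\infty$, Young's inequality shows that every solution satisfies

$$\sup_t\int(|p|+|E_{g_t}|)\,g_t<\infty.\tag{7}$$

By cutting off and mollifying, (2) extends to all $\phi\in C_b^1$. Taking $\phi=1$ gives conservation of mass.

## 3. The one-body computation

Fix $\phi\in C_c^\infty(\mathbb R^6)$ and put $\Phi_y(z)=K(q-y)\cdot\nabla_p\phi(z)$. Constants may depend on $\phi$ and $f$.

**Lemma 3.** *As $N\to\infty$,*

$$\Big\|\frac i\hbar\big[\tfrac12\hat p^2,\operatorname{Op}\phi\big]-\operatorname{Op}(p\cdot\nabla_q\phi)\Big\|_*\to0,\qquad \sup_y\Big\|\frac i\hbar[V_\beta(\cdot-y),\operatorname{Op}\phi]-\operatorname{Op}\Phi_y\Big\|_*\to0 .$$

*Proof.* Translation covariance and integration by parts in $p$ give

$$\tfrac i\hbar[\hat p,\operatorname{Op}\phi]=\operatorname{Op}(\nabla_q\phi),\qquad\tfrac i\hbar[x,\operatorname{Op}\phi]=-\operatorname{Op}(\nabla_p\phi).$$

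The kinetic commutator is therefore $\frac12\big(\hat p\cdot\operatorname{Op}(\nabla_q\phi)+\operatorname{Op}(\nabla_q\phi)\cdot\hat p\big)$. The first claim follows from $\|(\hat p-p)f_z\|=\sqrt\hbar\|\nabla f\|_2$.

For the second, consider one Gaussian $G_s(x)=e^{-s^2|x-y|^2}$. For $0<\tau<1$ put $u=s^2(x-y)G_s^\tau$ and $v=G_s^{1-\tau}$, so that $2uv=-\nabla G_s$. The identity $e^a-e^b=(a-b)\int_0^1e^{\tau a+(1-\tau)b}d\tau$ gives

$$G_s(x)-G_s(x')=-(x-x')\cdot\int_0^1\big(u(x)v(x')+v(x)u(x')\big)\,d\tau .$$

Multiply by the integral kernel of $\frac i\hbar\operatorname{Op}\phi$. With $\psi=\nabla_p\phi$, the result is

$$\frac i\hbar[G_s,\operatorname{Op}\phi]=\int_0^1\big(u\cdot\operatorname{Op}(\psi)\,v+v\operatorname{Op}(\psi)\cdot u\big)\,d\tau.\tag{8}$$

We compare (8) with $\operatorname{Op}(-\nabla G_s\cdot\psi)=\int_0^1\operatorname{Op}(2uv\cdot\psi)\,d\tau$ in two ways, uniformly in $y$.

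*The two operators are close.* We have $|u|\le s\tau^{-1/2}$, $|v|\le1$, $|\nabla u|\le Cs^2$ and $|\nabla v|\le Cs$. Also $\||x-q|f_z\|=C\sqrt\hbar$. So replacing $u,v$ by $u(q),v(q)$ in $|uf_z\rangle\langle vf_z|$ costs at most $Cs^2\tau^{-1/2}\sqrt\hbar$ in trace norm. Integrating in $z$ and $\tau$, the two operators differ by at most $Cs^2\sqrt\hbar$ in $\|\cdot\|_*$.

*Both are small for large $s$.* As a function of $q$, $\|uf_z\|^2$ is the convolution of $|u|^2$ with a probability density, and likewise for $v$. Hölder's and Young's inequalities give

$$\|u\cdot\operatorname{Op}(\psi)v\|_*\le\int|\psi|\,\|uf_z\|\,\|vf_z\|\,dz\le C\|u\|_4\|v\|_2=C's^{-5/4}\tau^{-7/8}(1-\tau)^{-3/4}.$$

The same bound holds for the adjoint and, by (5), for $\operatorname{Op}(uv\cdot\psi)$. It is integrable in $\tau$. So both operators have $\|\cdot\|_*$ at most $Cs^{-5/4}$.

Now integrate in $s$, using (1) and $K(\cdot-y)=-\frac2{\sqrt\pi}\int_0^\infty\nabla G_s\,ds$. For finite $L\le1/\beta$, use the first comparison when $s\le L$ and the second when $s>L$. The total error is at most $C(L^3\sqrt\hbar+L^{-1/4})$. Let $N\to\infty$ and then $L\to\infty$. ∎

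## 4. The Vlasov equation in operator norm

Write $\dot A(\phi)=\frac i\hbar[H,A(\phi)]$. The next lemma says that one quadratic polynomial approximates both $\dot A(\phi)$ and $b_\phi$.

**Lemma 4.** *Let $\phi\in C_c^\infty(\mathbb R^6)$ and $\eta>0$. There are finitely many $\psi_k\in C_c^\infty(\mathbb R^6)$ and $\chi_k=\chi_k(q)\in C_c^\infty(\mathbb R^3;[0,1])$ such that*

$$\limsup_{N\to\infty}\Big\|\dot A(\phi)-A(p\cdot\nabla_q\phi)-\sum_kA(\psi_k)A(\chi_k)\Big\|\le\eta,$$

$$\sup_{g\in\mathcal K}\Big|b_\phi(g)-g(p\cdot\nabla_q\phi)-\sum_kg(\psi_k)g(\chi_k)\Big|\le\eta.$$

*Proof.* The kernel $K$ is locally integrable and vanishes at infinity. Hence $y\mapsto\Phi_y\in L^1(\mathbb R^6)$ is continuous and vanishes at infinity. A partition of unity in $y$ gives $\psi_k,\chi_k$ with

$$\sup_y\Big\|\Phi_y-\sum_k\chi_k(y)\psi_k\Big\|_1\le\eta .$$

Since $b_\phi(g)=g(p\cdot\nabla_q\phi)+\int g(\Phi_y)\rho_g(y)\,dy$, the second claim follows.

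By Lemma 3, (3) and (4),

$$\dot A(\phi)=A(p\cdot\nabla_q\phi)+\frac1{N^2}\sum_{i\ne j}\operatorname{Op}(\Phi_{x_j})_i+o(1)$$

in operator norm. By (4) and (5), replacing $\Phi_y$ by $\sum_k\chi_k(y)\psi_k$ costs at most $\eta$. Adding the terms $i=j$ then costs $O(1/N)$ and turns the double sum into $\sum_kA(\psi_k)M(\chi_k)$. Finally, $\|M(\chi_k)-A(\chi_k)\|\le\|\chi_k-\chi_k*|f_0|^2\|_\infty\to0$. ∎

In particular, $\dot A(\phi)$ is bounded uniformly in $N$, and $b_\phi$ is Borel on $\mathcal K$. The formula for $b_\phi$ in the proof also gives $|b_\phi|\le C\|\phi\|_{C^1}$, where $C$ depends only on a ball containing $\operatorname{supp}\phi$.

## 5. Proof of Theorem 1

**Step 1. The initial state.** Let $e_1,\dots,e_N$ be the orbitals and $n=N^{-1}\sum_j|e_j|^2$. The kinetic energy per particle is at most $\frac12\int|p|^2g_0^N\le C$. The Lieb–Thirring inequality then gives $\|n\|_{5/3}\le C$.

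The exchange term is nonpositive, so the potential energy per particle is at most $\frac12\iint n(x)n(y)|x-y|^{-1}dx\,dy$. This is bounded because $|x|^{-1}\in L^{5/2}+L^\infty$. Thus

$$\langle\Psi_t,H\Psi_t\rangle=\langle\Psi_0,H\Psi_0\rangle\le CN.\tag{9}$$

Moreover, with $B=\operatorname{Op}\phi$, the variance of $A(\phi)$ in the Slater determinant $\Psi_0$ is

$$N^{-2}\operatorname{Tr}\big(\gamma_0B(1-\gamma_0)B\big)\le\|\phi\|_\infty^2/N.\tag{10}$$

The Slater property is not used again.

**Step 2. A commutative algebra.** Consider the $C^*$-algebra of bounded sequences $(F_N)$ of operators on $L_a^2(\mathbb R^{3N})$, modulo sequences tending to zero in norm. Its norm is $\limsup_N\|F_N\|$. Let $\mathfrak A$ be the closed unital subalgebra generated by

$$R=(1+H/N)^{-1}\qquad\text{and}\qquad A(\phi),\quad\phi\in C_c^\infty(\mathbb R^6).$$

It is separable by (5). It is commutative by (3) and the identity $[R,A(\phi)]=\frac{i\hbar}NR\dot A(\phi)R$.

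A character of $\mathfrak A$ is determined by its value $r\in[0,1]$ on $R$ and its values on the $A(\phi)$. The latter form a positive linear functional obeying the bound on $\|A(\phi)\|$ in (5). They therefore equal $g(\phi)$ for a unique $g\in\mathcal K$.

Gelfand's theorem now identifies $\mathfrak A$ with $C(S)$ for a compact set $S\subset[0,1]\times\mathcal K$. Under this identification $R$ is the function $r$, and $A(\phi)$ is the function $g(\phi)$.

**Step 3. Energy and force on $S$.** By (6), $RA(\phi)R\le2R+C\hbar$ whenever $0\le\phi\le|p|^2$. Letting $\phi\in C_c^\infty$ approach $|p|^2$ from below gives

$$\int|p|^2g\le2/r\qquad\text{for }(r,g)\in S\text{ with }r>0.\tag{11}$$

Let $\chi=\chi(q)$ be as in Lemma 4, and let $\theta_L(p)\in C_c^\infty(\mathbb R^3;[0,1])$ equal one for $|p|\le L$. The operator $B=A(\chi(1-\theta_L))$ satisfies $0\le B\le1$. Since $\chi(1-\theta_L)\le|p|^2/L^2$,

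$$\|BR\|^2\le\|RBR\|\le C/L^2 .$$

So $A(\chi)R=\lim_LA(\chi\theta_L)R$ belongs to $\mathfrak A$ and is the function $r\,g(\chi)$. Lemma 4 now shows that

$$\dot A(\phi)R\ \text{ belongs to }\mathfrak A\text{ and is the function }r\,b_\phi(g).\tag{12}$$

**Step 4. The Liouville equation.** For each monomial $F=A(\phi_1)\cdots A(\phi_n)R^k$, the function $t\mapsto\langle\Psi_t,F\Psi_t\rangle$ is Lipschitz uniformly in $N$. By separability and the Arzelà–Ascoli theorem, there is one subsequence along which these expectations converge for all $F\in\mathfrak A$ and all $t$. The limits are states on $C(S)$. Hence

$$\langle\Psi_t,F\Psi_t\rangle\to\int_SF\,d\pi_t\tag{13}$$

for a weakly continuous family of probability measures $\pi_t$.

By (10), $g=g^{\rm in}$ holds $\pi_0$-almost surely. Also $(R+\eta)^{-1}\le1+H/N$ for every $\eta>0$, so (9) gives $\int r^{-1}d\pi_t\le C$. In particular $r>0$ holds $\pi_t$-almost surely.

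Take a monomial $F$ with $k\ge1$. Expand $\frac i\hbar[H,F]$ by the Leibniz rule. In each term, move one factor $R$ next to $\dot A(\phi_l)$, using Step 2. By (12), (13) and bounded convergence, Heisenberg's equation becomes

$$\int\Theta\,d\pi_t-\int\Theta\,d\pi_0=\int_0^t\!\!\int\sum_{l=1}^n\frac{\partial\Theta}{\partial\xi_l}\,b_{\phi_l}(g)\,d\pi_s\,ds,\qquad\xi_l=g(\phi_l),\tag{14}$$

with $\Theta=r^k\xi_1\cdots\xi_n$.

For an arbitrary polynomial $\Theta(r,\xi)$, apply this to $(1-(1-r)^m)\Theta$ and let $m\to\infty$, using $r>0$. Polynomial approximation then gives (14) for every $\Theta\in C^1(\mathbb R^{n+1})$.

**Step 5. Superposition.** Choose a sequence $(\phi_l)$ in $C_c^\infty$ such that every test function is a $C^1$ limit of members supported in a common ball. The map
$$(r,g)\mapsto(r,g(\phi_1),g(\phi_2),\dots)$$
embeds $S$ as a compact subset of $\mathbb R^{\mathbb N}$. Equation (14) is the continuity equation for the vector field $(0,b_{\phi_1},b_{\phi_2},\dots)$, extended by zero outside $S$. Its components are bounded and Borel.

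The superposition principle gives a random integral curve with marginals $\pi_t$. Almost surely it lies in $S$ at rational times, and hence at all times. Its coordinate $r$ is constant and positive, so (11) bounds its kinetic energy uniformly in time. It satisfies (2) for each $\phi_l$, and hence for every test function. Thus $g$ is almost surely a solution with datum $g^{\rm in}$.

**Step 6. Conclusion.** By (13), $g^N_t(\phi)\to\mathbb Eg_t(\phi)$ for all $\phi\in C_c^\infty$. Solutions conserve mass, so $\mathbb Eg_t$ is a probability density, and the subsequence $g_t^N$ is tight. Since $g_t^N\le\kappa$, it converges weakly in $L^1$. This proves (a).

If the solution is unique, (a) shows that every subsequence has a further subsequence converging to it. This proves (b). ∎

## 6. Proof of Theorem 2

This section is purely classical. The decay condition is that of Miot [15], and the weighted distance is in the spirit of Lazarovici and Pickl [16]. Truncating the distance lets us assume nothing extra about the competing solution.

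**(a)** We use the theorem of Lions and Perthame [17]: a nonnegative datum in $L^1\cap L^\infty$ with all momentum moments finite has a weak solution, obeying the same $L^1$ and $L^\infty$ bounds, whose momentum moments are all bounded on $[0,T]$.

Call this solution $g^*$. Its ninth moment bounds $\rho_{g^*}$ in $L^4$, so $E_{g^*}$ is bounded. Let $g$ be any solution with the same datum.

By (7) and the superposition principle in $\mathbb R^6$, there are random curves $Z=(Q,P)$ and $Z^*=(Q^*,P^*)$ with marginals $g_t$ and $g_t^*$. They solve $\dot Q=P$, $\dot P=E_{g_t}(Q)$ and the starred analogue. By conditioning on the initial point, couple them so that $Z_0=Z_0^*$.

For $L\ge1$ let $\Omega_L=\{\sup_t|P_t^*|^3\le L\}$. Since $E_{g^*}$ is bounded, $\mathbb P(\Omega_L^c)\le Ce^{-cL}$ for some $c\in(0,1]$. Define

$$\delta_t=\min\big(1,\ L|Q_t-Q_t^*|+|P_t-P_t^*|\big)\ \text{ on }\Omega_L,\qquad\delta_t=1\ \text{ on }\Omega_L^c .$$

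Put $D(t)=\mathbb E\delta_t$ and $G=\{\delta_t<1\}$, so that $\mathbb P(G^c)\le D(t)$.

On $G$ both momenta are at most $2L^{1/3}$. Since $g_t,g_t^*\le\kappa$, the laws of $Q_t$ and $Q_t^*$ restricted to $G$ have densities at most $L$. Any density $\sigma\le L$ of mass at most one satisfies

$$\int\sigma(x)|K(x-y)|\,dx\le CL,\qquad\int\sigma(x)|K(x-y)-K(x-y')|\,dx\le CL\big(L|y-y'|+e^{-L}\big).\tag{15}$$

For the first bound, split at $|x-y|=1$. This also gives the second when $d=|y-y'|\ge1$. When $d<1$, splitting at $|x-y|=2d$ and $|x-y|=2$ gives $CLd(1+\log\frac1d)$, and $d(1+\log\frac1d)\le Ld+e^{-L}$.

Let tildes denote an independent copy of $(Z,Z^*)$. For almost every $t$,

$$D'\le LD+\mathbb E\Big[\mathbf 1_G\,\big|K(Q-\tilde Q)-K(Q^*-\tilde Q^*)\big|\Big].$$

On $\tilde G^c$, integrate over the first copy and use the first bound in (15). This contributes at most $CLD$.

On $\tilde G$, insert $\pm K(Q-\tilde Q^*)$. Apply the second bound in (15), integrating over $Q$ in the first difference and over $\tilde Q^*$ in the second. This contributes at most $CL(D+e^{-L})$.

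Hence $D'\le C_0L(D+e^{-L})$ with an absolute constant $C_0$. Suppose that $Z_{t_0}=Z_{t_0}^*$ almost surely. Then $D(t_0)\le Ce^{-cL}$, and Grönwall's lemma gives

$$\mathbb E\min(1,|Z_t-Z_t^*|)\le D(t)\le Ce^{(C_0(t-t_0)-c)L}.$$

Letting $L\to\infty$ shows that $Z_t=Z^*_t$ almost surely for $0\le t-t_0\le c/(2C_0)$. Finitely many such steps cover $[0,T]$, so $g=g^*$.

**(b)** By Lemma 4, $b_\phi$ is continuous on the compact set $\{g\in\mathcal K:\int|p|^2g\le m\}$. By the Arzelà–Ascoli theorem, the solutions with values in this set form a compact subset of $C([0,T];\mathcal K)$. Fix a metric on the latter space. The data admitting two such solutions at distance at least $1/m$ then form a closed subset $\mathcal D_m$ of $\mathcal D$.

By (a), $\mathcal D_m$ contains no compactly supported datum. Compactly supported data are dense in $\mathcal D$: truncate $g$, and restore its mass by adding a small multiple of $(\kappa-g)\mathbf 1_B$, where $B$ is a fixed ball with $\kappa|B|\ge2$. So each $\mathcal D_m$ is nowhere dense. Every datum in $\mathcal D$ with two solutions lies in some $\mathcal D_m$, $m\in\mathbb N$. ∎

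## 7. The gap in the original proof

We refer to the arXiv version of [1]. The proofs of Propositions 4.2 and 4.3 there substitute $w=q+\sqrt\hbar\,\tilde w$ and $u=q+\sqrt\hbar\,\tilde u$. They turn the condition $|w-u|\le\hbar^\alpha$ into $|\tilde w-\tilde u|\le\hbar^{\alpha+1/2}$. The correct exponent is $\alpha-1/2$. With this correction, the bound on the mean-field residual $\mathcal R_2$ becomes $\beta_N^{-2}\hbar^{\frac32(\alpha-\frac32)}$, which diverges because $\alpha<1$.

Adjusting exponents cannot repair that argument, because it never uses the Slater property. Take two sequences of Slater determinants $\Psi^a,\Psi^b$ as in Theorem 1, with orbitals supported in two disjoint balls and with limits $g^a,g^b$. The one- and two-particle density matrices of $(\Psi^a+\Psi^b)/\sqrt2$ are the averages of those of $\Psi^a$ and $\Psi^b$. For this state, $\mathcal R_2$ tends to a nonzero multiple of $(E_{g^a}-E_{g^b})(g^a-g^b)$, whose $p$-divergence does not vanish.

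Theorem 1(a) identifies what remains open. The limit $\bar g=\mathbb Eg$ satisfies

$$\partial_t\bar g+p\cdot\nabla_q\bar g+E_{\bar g}\cdot\nabla_p\bar g=-\nabla_p\cdot\mathbb E\big[(E_g-E_{\bar g})(g-\bar g)\big].$$

The right side vanishes when the solution is unique. We do not know whether it must vanish for Slater determinants whose limiting datum has several solutions.
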